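\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{addendum}[thm]{Addendum}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\times}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\St}{\mathrm{St}}

\begin{document}

\title{Smoothability of closed 4-manifolds is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether a closed topological
$4$--manifold admits a smooth structure, or equivalently a
triangulation. This answers a question of Bastl et al. Our examples
come from the reflection trick, and are obstructed by the $10/8$
inequality in a finite cover. Each nonsmoothable one is the connected
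sum of a smooth aspherical manifold and a simply connected manifold.
The problem remains undecidable among manifolds with the cohomology
ring of a fixed $p\CP\#q\CPb$.
\end{abstract}

\maketitle

\section{Introduction}

Closed $4$--manifolds without smooth structures first appeared in
Freedman's work~\cite{Freedman}. Donaldson~\cite{Donaldson} soon
showed that the Kirby--Siebenmann invariant is not the only
obstruction, and Furuta's $10/8$ inequality~\cite{Furuta} rules out
many more spin manifolds. Further obstructions for manifolds with
nontrivial fundamental group were found by Lee--Li~\cite{LeeLi},
Bohr~\cite{Bohr}, Friedl--Hambleton--Melvin--Teichner~\cite{FHMT},
Fr{\o}yshov~\cite{Froyshov}, and Nakamura~\cite{Nakamura}.
In the simply connected case, the $11/8$ conjecture would complete the
list and turn smoothability into a finite computation.
Bastl et al.~\cite[Question~1.6]{Bastl} ask whether there is an
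algorithm that decides if a given topological $4$--manifold is
smoothable.

Undecidability in dimension four goes back to Markov~\cite{Markov},
and has seen much recent progress~\cite{FHK,KLR,DKLR}, including the
topological unrecognizability of $S^4$~\cite{TwoRelator}. The manifolds
in these arguments are triangulated, hence smooth from the start. As
far as we know, the smoothability question has remained open. Any
obstruction that can be computed from the manifold is of no use for a
negative answer. This excludes the Kirby--Siebenmann invariant, as well
as a direct appeal to the theorems of Donaldson and Furuta.

Our argument resembles Baykur's construction of nonorientable
exotica~\cite{Baykur}, which builds on work of
Davis--Hayden--Huang--Ruberman--Sunukjian~\cite{DHHRS}. His closed
manifolds have $w_1\ne0$, so they lack the orientation that gauge theory
needs. He places the relevant information in a compact chamber, closes
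up the chamber by reflections, and recovers the information in a cover.
We do the same with $w_2$ in place of $w_1$, and with the $10/8$
inequality in place of his genus bounds. The difference is that $w_1$
always dies in a double cover, whereas the degree of a cover that kills
$w_2$ has no computable bound. Write $E$ for Freedman's closed simply
connected manifold with positive definite intersection form $E_8$.

\begin{thm}\label{thm:main}
There is no algorithm that decides whether a closed orientable
topological $4$--manifold is smoothable. More precisely, from each
$n\ge0$ one can compute a closed oriented triangulated $4$--manifold
$Q_n$ and an integer $k_n\ge1$ so that the manifolds
\[
Z_n=Q_n\,\#\,(S^2\x S^2)\,\#\,2k_nE
\]
have the following properties:
\begin{enumerate}
\item the set of $n$ for which $Z_n$ is smoothable is not recursive;
\item if $Z_n$ is not smoothable, then $Q_n$ is aspherical;
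\item every $Z_n$ has trivial Kirby--Siebenmann invariant, and
$Z_n\#\CP$ is smoothable.
\end{enumerate}
\end{thm}

By the $3$--dimensional Poincar\'e conjecture, a $4$--manifold is
homeomorphic to a simplicial complex exactly when it is smoothable.
So triangulability of closed $4$--manifolds is undecidable as well.

The proof occupies Section~\ref{sec:construction} and runs as follows.
We start from a machine with two halting states, for which no algorithm
separates the inputs leading to one state from those leading to the
other. For each input $n$ we build a $2$--handlebody $X_n$ with a single
odd framing. If the machine halts in the first state, then $X_n$
contains an immersed sphere of odd self-intersection. Otherwise $X_n$
is aspherical, and if the machine halts in the second state, then $X_n$
has a finite spin cover. Each of these properties passes to the closed
manifold $Q_n$ that Davis's reflection trick~\cite{Davis} assembles from
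copies of $X_n$. An odd sphere lets us trade $S^2\x S^2$ for
$\CP\#\CPb$, which absorbs all the copies of $E$ and makes $Z_n$
smoothable. A finite spin cover of $Z_n$ instead violates the $10/8$
inequality. Applying this inequality to a spin cover is an idea
of~\cite{LeeLi,Bohr}, and~\cite{FHMT} uses Donaldson's theorem in
finite covers to obstruct smoothings.
In Section~\ref{sec:remarks} we fix the cohomology ring of the examples,
draw some consequences, and explain what the method leaves open.

\subsection*{Conventions and preliminary definitions}
Manifolds and their covers are connected, and are oriented unless we say
otherwise. We write $\cong$ for diffeomorphism, $\approx$ for
homeomorphism, $\sigma$ for the signature, and $\Z_m$ for the integers
modulo $m$. Two disjoint sets $S_0,S_1$ of natural numbers are
\emph{recursively inseparable} if no recursive set contains $S_0$ and
is disjoint from $S_1$.

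A topological manifold has to be given to an algorithm by finite data.
We give a compact triangulated $4$--manifold whose boundary is an
integral homology sphere, with the understanding that the boundary is
filled by Freedman's contractible manifold. This is the format
of~\cite{Bastl}, except that the smooth part need not be simply
connected. Since $E$ is the $E_8$ plumbing filled in this way, such a
description of $Z_n$ can be computed from $Q_n$ and $k_n$.
Theorem~\ref{thm:main} applies equally to any other format in which one
can effectively form the connected sum of a triangulated manifold with
copies of $E$.

For a smooth $4$--manifold $M$, let $\Pi(M)$ be the fundamental group
of its oriented frame bundle. Let $z=z_M\in\Pi(M)$ be the image of the
generator of $\pi_1(SO(4))=\Z_2$. There is an exact sequence
\[
\pi_2(M)\xrightarrow{\ w_2\ }\Z_2\longrightarrow\Pi(M)
\longrightarrow\pi_1(M)\longrightarrow1,
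\]
so $z$ is central and $z^2=1$. We use two standard facts.
\begin{enumerate}
\item[(F1)] $z_M=1$ if and only if $M$ contains an \emph{odd sphere},
that is, an immersed $2$--sphere of odd homological self-intersection.
\item[(F2)] $M$ has a finite spin cover if and only if $z_M$ has
nontrivial image in some finite quotient of $\Pi(M)$.
\end{enumerate}
The first follows from the sequence. For the second, the group
$\Pi(\widehat M)$ of a cover $\widehat M$ is the preimage of
$\pi_1(\widehat M)$ in $\Pi(M)$, and a spin structure on $\widehat M$
is an index two subgroup of $\Pi(\widehat M)$ not containing $z$.
If the cover is finite, the normal core of this subgroup has finite
index and does not contain $z$. Conversely, if $K$ is a normal subgroup
of finite index not containing $z$, then $K\x\langle z\rangle$ is the
group of a finite spin cover.

\section{The construction}\label{sec:construction}

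We first need a group in which it is hard to tell trivial elements from
those that survive in a finite quotient. Results of this kind are due to
Slobodskoi~\cite{Slobodskoi} and Kharlampovich~\cite{Kharlampovich};
see also Bridson--Wilton~\cite{BridsonWilton}. We include a short proof
of the form we need. Its first half is Gurevich's argument for
semigroups~\cite{Gurevich}.

For an associative ring $R$ with unit, the Steinberg group $\St_6(R)$
has generators $x_{ij}(r)$, where $r\in R$ and $1\le i\ne j\le6$.
Its relations are
\begin{equation}\label{eq:steinberg}
x_{ij}(r)x_{ij}(s)=x_{ij}(r+s),\qquad
[x_{ij}(r),x_{jk}(s)]=x_{ik}(rs)\quad(i\ne k),
\end{equation}
together with $[x_{ij}(r),x_{kl}(s)]=1$ for $j\ne k$ and $i\ne l$.
It maps to $GL_6(R)$ by sending the generators to elementary matrices.
By Krsti\'c--McCool~\cite[Theorem~3]{KrsticMcCool}, the group $\St_6(R)$
is finitely presented whenever $R$ is a finitely presented ring.

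\begin{lem}\label{lem:group}
There are recursively enumerable, recursively inseparable sets
$S_0,S_1$, a finitely presented group $G$, and a computable sequence of
words $g_n$ in its generators such that:
\begin{enumerate}
\item if $n\in S_0$, then $g_n=1$ in $G$;
\item if $n\in S_1$, then $g_n$ has order two in some finite quotient
of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a recursively inseparable pair $S_0,S_1$ of recursively enumerable
sets~\cite[Chapter~7]{Rogers}. By~\cite{Minsky}, there is a deterministic
machine with finitely many states and $\ell$ counters which, started
with $n$ in the first counter and zero in the others, halts in the state
$h_i$ exactly when $n\in S_i$. The states $h_0,h_1$ carry no instruction.
Every other state $q$ carries one instruction, of one of two types:
\begin{itemize}
\item add one to counter $i$ and go to state $q'$;
\item if counter $i$ is positive, subtract one and go to $q'$, and
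otherwise go to $q''$.
\end{itemize}
We add a clock, whose value is a nonnegative integer that increases by
one at each step. A \emph{configuration} consists of a state $q$, a
clock value $T$, and counter values $m_1,\ldots,m_\ell$.

Let $\mathcal M$ be the monoid generated by the states and by letters
$c,a_1,e_1,\ldots,a_\ell,e_\ell$, with the following relations. The
letter $c$ commutes with all $a_i$ and $e_i$, and letters with different
indices $i$ commute. An instruction of the first type gives the first
relation below, and one of the second type gives the other two:
\begin{equation}\label{eq:machine}
q=q'c\,a_i,\qquad q\,a_i=q'c,\qquad q\,e_i=q''c\,e_i.
\end{equation}
We represent a configuration by the word
$q\,c^T a_1^{m_1}e_1\cdots a_\ell^{m_\ell}e_\ell$, and by the finitely
many words obtained from it by commuting letters. Each step of the
machine is then an equality in $\mathcal M$. Conversely, applying a
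relation~\eqref{eq:machine} to such a word, in either direction, gives a
word that represents the successor or a predecessor of the
configuration. Here we use that $e_i$ cannot be moved past $a_i$.
Let $u_n$ represent the initial configuration for the input $n$, with
$T=0$. Put
\[
R=\Z_2[\mathcal M]/(h_0),
\]
which is a finitely presented ring. If $n\in S_0$, then $u_n=0$ in $R$.

Suppose $n\in S_1$, and let the machine halt after $T$ steps. Since it
is deterministic, any configuration joined to the initial one by forward
and backward steps leads to the same final configuration. Because of the
clock, it does so in at most $T$ steps. A configuration has finitely many
predecessors, so only finitely many words equal $u_n$ in $\mathcal M$.
None of them contains $h_0$. It follows that the ideal
\[
I=\{m\in\mathcal M\mid u_n\notin\mathcal Mm\mathcal M\}
\]
has finite complement, contains $h_0$, and does not contain $u_n$.
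Thus $u_n$ is nonzero in the finite quotient ring
$\overline R=\Z_2[\mathcal M]/\Z_2[I]$ of $R$.

Take $G=\St_6(R)$ and $g_n=x_{12}(u_n)$. Fix a finite presentation of
$G$, along with words for the elements $x_{ij}(y)$, where $y$ runs over
the generators of $\mathcal M$. The commutator relation
in~\eqref{eq:steinberg} then computes a word for $g_n$. If $n\in S_0$,
then $g_n=x_{12}(0)=1$. If $n\in S_1$, the image of $g_n$ in the finite
group $GL_6(\overline R)$ is a nontrivial elementary matrix. It has
order two, since $\overline R$ has characteristic two.
\end{proof}

We now turn these words into chambers. The relation that ties $g_n$ to
the central involution $z$ is a device used by Slofstra~\cite{Slofstra}
in the study of nonlocal games.

\begin{lem}\label{lem:chambers}
From each $n$ one can compute a Kirby diagram of a compact smooth
$4$--manifold $X_n$, with handles of index at most two, such that:
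\begin{enumerate}
\item if $n\in S_0$, then $X_n$ contains an odd sphere;
\item if $n\in S_1$, then $X_n$ has a finite spin cover;
\item if $n\notin S_0$, then $X_n$ is aspherical.
\end{enumerate}
\end{lem}

\begin{proof}
Write $G=F/\langle\!\langle r_1,\ldots,r_m\rangle\!\rangle$, where $F$
is free of finite rank and each $r_j\ne1$. We may assume that $g_n\ne1$
in $F$, replacing it with $r_1$ otherwise.

The presentation of $G$ is not aspherical, so we impose its relators only
when $n\in S_0$. To do this we use an auxiliary group. The presentation
\[
\langle\alpha,\beta,\gamma,\delta\mid
\alpha^{-i}\beta\alpha^i=\gamma^{-i}\delta\gamma^i
\ \text{for } i\in S_0\rangle
\]
describes an amalgam of two free groups, and its relations match free
bases of the amalgamated subgroups. Its presentation complex is
therefore aspherical, and
$\alpha^{-n}\beta\alpha^n\gamma^{-n}\delta^{-1}\gamma^n$ is trivial
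exactly when $n\in S_0$. We can make the set of relators recursive
without changing the homotopy type: add a generator $\eta$ and the
relator $\eta$, and multiply the relator for $i$ by $\eta^{T}$, where $T$
is the running time on input $i$. Sapir~\cite{Sapir} proved that a
finitely generated group with a recursive aspherical presentation embeds
in a group with a finite aspherical presentation. So there are a group
$B$ with a finite aspherical presentation and computable words $b_n$
such that
\[
b_n=1\text{ in }B\quad\Longleftrightarrow\quad n\in S_0.
\]
The group $B$ is torsion-free, since it has a finite classifying space.

Let $\mathcal P_n$ be the presentation whose generators are those of $B$
and $F$, together with $t_1,\ldots,t_m,t$. Its relators are those of $B$,
together with
\[
t_jb_nt_j^{-1}(b_nr_j)^{-1}\quad(1\le j\le m)
\qquad\text{and}\qquad[t,g_n].
\]
Draw a dotted unlink with one component for each generator, and a link in
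its complement representing the relators. Give the curve for $[t,g_n]$
framing $1$, and give all other curves framing $0$. This defines $X_n$.

The dotted circles exhibit the union of the $0$- and $1$-handles as a
subset of $D^4$. The trivialization of $TD^4$ identifies the group $\Pi$
of this $1$--handlebody with the product of a free group and
$\langle z\rangle$. By van Kampen's theorem for the frame bundles, a
$2$-handle attached along a relator $r$ kills either $r$ or $rz$. It
kills $r$ exactly when the spin structure from $D^4$ extends over it,
which happens exactly when its framing is
even~\cite[Section~5.7]{GS}. Hence $\Pi(X_n)$ is generated by $B$, $F$,
$t_1,\ldots,t_m,t$ and a central element $z$, subject to
\begin{equation}\label{eq:frame-group}
z^2=1,\qquad t_jb_nt_j^{-1}=b_nr_j\quad(1\le j\le m),\qquad [t,g_n]=z.
\end{equation}

If $n\in S_0$, then $b_n=1$, so~\eqref{eq:frame-group} gives $r_j=1$ for
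all $j$. Then $g_n=1$ by Lemma~\ref{lem:group}, and so $z=1$. By~(F1),
this proves the first claim.

If $n\in S_1$, choose a finite quotient $\overline G$ of $G$ in which
$g_n$ has order two. Left multiplication by $g_n$ is a free involution
of the set $\overline G$. So there is a function
$\varepsilon\colon\overline G\to\{\pm1\}$ with
$\varepsilon(g_ny)=-\varepsilon(y)$ for all $y$. Let $F$ act on
$\Z[\overline G]$ by left multiplication, let $B$ and the $t_j$ act
trivially, and set
\begin{equation}\label{eq:representation}
t\cdot y=\varepsilon(y)\,y,\qquad z\cdot y=-y\qquad(y\in\overline G).
\end{equation}
The $r_j$ act trivially, and $t$ anticommutes with $g_n$, so the
relations~\eqref{eq:frame-group} hold. We obtain a homomorphism from
$\Pi(X_n)$ to a finite group of signed permutation matrices, which sends
$z$ to minus the identity. By~(F2), this proves the second claim.

Finally, let $n\notin S_0$. Then $b_n$, $b_nr_j$ and $g_n$ are nontrivial
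in the torsion-free group $B*F$, so they have infinite order. Up to
homotopy, the complex of $\mathcal P_n$ is obtained from the aspherical
complex for $B*F$ by attaching $m+1$ annuli. The $j$th annulus joins
$b_n$ to $b_nr_j$, and the last joins $g_n$ to itself. This is a graph
of aspherical spaces with $\pi_1$-injective edge maps, so it is
aspherical. It is homotopy equivalent to $X_n$.
\end{proof}

Next we close up the chambers, using the reflection construction as
in~\cite[Section~3]{DHHRS} and~\cite[Section~2]{Baykur}. Compute a smooth
triangulation of $X_n$ from its diagram and take the barycentric
subdivision. The induced triangulation $\mathcal T$ of $\partial X_n$ is
then flag. Let $V$ be its vertex set. The $3$--cell
$M_v\subset\partial X_n$ dual to $v\in V$ is the \emph{mirror} of $v$,
and the mirrors make $X_n$ a manifold with corners. Put
$A=\bigoplus_{v\in V}\Z_2$ and
\[
Q_n=(A\x X_n)/\!\sim,
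\]
where $(a,x)\sim(a',x)$ if $a_v=a'_v$ for all $v$ with $x\notin M_v$.
This is the quotient of Davis's reflection manifold by the commutator
subgroup of the right-angled Coxeter group of $\mathcal T$.

By~\cite[Section~3.3]{DHHRS} and~\cite[Lemma~3]{Baykur}, $Q_n$ is a
closed orientable smooth $4$--manifold, and it is aspherical if $X_n$ is.
Each basis vector of $A$ acts on $Q_n$ as a reflection and reverses
orientation, so $\sigma(Q_n)=0$. After one more barycentric subdivision
of $X_n$ the mirrors are full subcomplexes, and gluing the $2^{|V|}$
chambers gives a triangulation of $Q_n$ computable from $n$.

The next lemma carries the remaining properties of the chamber over to
$Q_n$. It is the analogue here of the survival of genus bounds
in~\cite{DHHRS,Baykur}. The description of the tangent bundle in its
proof is well known; compare Davis--Hausmann~\cite{DavisHausmann}, who
used the reflection trick to build nonsmoothable manifolds in high
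dimensions.

\begin{lem}\label{lem:reflection}
If $X_n$ contains an odd sphere, so does $Q_n$. Moreover, $Q_n$ has a
finite spin cover if and only if $X_n$ does.
\end{lem}

\begin{proof}
The chamber is a codimension zero submanifold of $Q_n$. This gives the
first claim, and shows that a finite spin cover of $Q_n$ restricts to
one of $X_n$, after passing to a component.

For the converse, let $p\colon Q_n\to X_n$ be the folding map
$p[a,x]=x$. Enlarge $X_n$ slightly to an open manifold $X_n^+$, and
choose smooth defining functions $f_v\colon X_n^+\to\R$ for the mirrors.
That is, $X_n$ is the set where all $f_v\ge0$, we have
$M_v=X_n\cap f_v^{-1}(0)$, and at each point of $X_n$ the functions that
vanish there have independent differentials. The map
\[
[a,x]\longmapsto
\Bigl(x,\bigl((-1)^{a_v}\sqrt{f_v(x)}\bigr)_{v\in V}\Bigr)
\]
is a homeomorphism from $Q_n$ onto
\[
\{(x,u)\in X_n^+\x\R^V\mid u_v^2=f_v(x)\text{ for all }v\in V\}.
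\]
These equations are regular. Indeed, the equation for $v$ has nonzero
$u_v$-derivative if $u_v\ne0$, and the remaining equations have the
independent differentials $-df_v$. So the solution set is a submanifold
with trivial normal bundle. Stiefel--Whitney classes of closed manifolds
are homeomorphism invariants, and therefore
\[
w_2(Q_n)=p^*w_2(X_n).
\]
Pulling back a finite spin cover of $X_n$ along $p$ gives a finite spin
cover of $Q_n$.
\end{proof}

It remains to see how these two alternatives affect smoothability.

\begin{lem}\label{lem:smoothing}
Let $Q$ be a closed smooth $4$--manifold with $\sigma(Q)=0$, homotopy
equivalent to a finite complex with at most $k$ cells of dimension two,
where $k\ge1$. Put $Z=Q\,\#\,(S^2\x S^2)\,\#\,2kE$.
\begin{enumerate}
\item If $Q$ contains an odd sphere, then
$Z\approx Q\,\#\,(16k+1)\CP\,\#\,\CPb$. In particular, $Z$ is smoothable.
\item If $Q$ has a finite spin cover, then no finite cover of $Z$ is
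homotopy equivalent to a closed smooth $4$--manifold.
\end{enumerate}
\end{lem}

\begin{proof}
The two surgeries on a trivial loop in $Q$ produce $Q\#(S^2\x S^2)$ and
$Q\#\CP\#\CPb$. Sweeping the loop across an odd sphere is an isotopy that
exchanges its two framings, so in that case the two manifolds are
diffeomorphic. This is Wall's observation~\cite{Wall}; see
also~\cite[Section~5.2]{GS}. The simply connected manifold
$\CP\#\CPb\#2kE$ has an odd indefinite intersection form. Its
Kirby--Siebenmann invariant is trivial, since the invariant is additive
and $2k$ is even. By Freedman's classification~\cite{Freedman,FQ}, it is
homeomorphic to $(16k+1)\CP\#\CPb$. This proves~(1).

For~(2), every cover of $Z$ of finite degree $d$ has the form
\[
\widehat Z=\widehat Q\,\#\,d(S^2\x S^2)\,\#\,2kdE,
\]
where $\widehat Q$ is a cover of $Q$ of degree $d$. Suppose that
$\widehat Z$ is homotopy equivalent to a closed smooth $4$--manifold $M$.
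After passing to a further finite cover, we may assume that $\widehat Q$
is spin. Then $w_2(\widehat Z)=0$, so $M$ is spin. We have
$\sigma(\widehat Q)=0$ and $b_2(\widehat Q)\le kd$. Hence
\begin{equation}\label{eq:count}
|\sigma(M)|=16kd,\qquad b_2(M)\le(k+2+16k)d\le19kd.
\end{equation}
Furuta's theorem~\cite{Furuta} says that a closed smooth spin
$4$--manifold with indefinite intersection form satisfies
$b_2\ge\frac{10}{8}|\sigma|+2$, whatever its fundamental group. The form
of $M$ is indefinite because of the $S^2\x S^2$ summands. So
$b_2(M)\ge20kd+2$, which contradicts~\eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the triangulated manifolds $Q_n$ above, and let $k_n$ be the number
of $2$--simplices of $Q_n$. Let $S$ be the set of $n$ for which $Z_n$ is
smoothable.

If $n\in S_0$, then $Q_n$ contains an odd sphere by
Lemmas~\ref{lem:chambers} and~\ref{lem:reflection}. So $n\in S$ by
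Lemma~\ref{lem:smoothing}(1). If $n\in S_1$, the same two lemmas give a
finite spin cover of $Q_n$. So $n\notin S$ by
Lemma~\ref{lem:smoothing}(2). Thus $S$ contains $S_0$ and is disjoint
from $S_1$, and it cannot be recursive. Since $Z_n$ is computable from
$n$, no algorithm decides smoothability.

If $Z_n$ is not smoothable, then $n\notin S_0$. In this case $X_n$ is
aspherical by Lemma~\ref{lem:chambers}, and so is $Q_n$.

Finally, the Kirby--Siebenmann invariant of $Z_n$ vanishes by
additivity. Freedman's classification gives
\[
(S^2\x S^2)\,\#\,2k_nE\,\#\,\CP\approx(16k_n+2)\CP\,\#\,\CPb,
\]
so $Z_n\#\CP$ is smoothable.
\end{proof}

\section{Final remarks}\label{sec:remarks}

The Betti numbers of the $Z_n$ vary with $n$. At the cost of
asphericity, we can hold the entire cohomology ring fixed.

\begin{addendum}\label{add:homology}
There are integers $p,q\ge1$ and a computable sequence of closed
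topological $4$--manifolds $Z'_n$, each with the integral cohomology ring
and the Kirby--Siebenmann invariant of $p\CP\#q\CPb$, such that
$Z'_n\approx p\CP\#q\CPb$ for $n\in S_0$ and $Z'_n$ is not smoothable
for $n\in S_1$.
\end{addendum}

\begin{proof}
Consider the rings $R_n=\Z_3[\Pi(X_n)]/(z+1)$. Our presentations of the
groups $\Pi(X_n)$ all have the same generators and the same number of
relators. So $R_n=\Lambda/(\rho_1,\ldots,\rho_s)$, where the finitely
generated free ring $\Lambda$ and the number $s$ are fixed, and the
$\rho_i$ are computable from $n$. If $n\in S_0$, then $z=1$, so $R_n=0$.
If $n\in S_1$, reducing~\eqref{eq:representation} modulo $3$ gives a
unital homomorphism $R_n\to M_N(\Z_3)$, where $N=|\overline G|$.

Fix a finite presentation of $\St_6(\Lambda)$. Let $\zeta$ be a product
of elements $x_{ij}(\pm1)$ whose image in $SL_6(\Z)$ is minus the
identity. Add the relators $x_{12}(\rho_1),\ldots,x_{12}(\rho_s)$, which
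are computable using~\eqref{eq:steinberg}, and the relator $\zeta$. The
resulting presentation has $g$ generators and $r$ relators, with $g$ and
$r$ independent of $n$. Build a $2$--handlebody $X'_n$ from it as in
Lemma~\ref{lem:chambers}, with framing $1$ on $\zeta$ and framing $0$ on
the other relators. Then
\[
\Pi(X'_n)=\bigl(\St_6(\Lambda)\x\langle z\mid z^2\rangle\bigr)\big/
\langle\!\langle x_{12}(\rho_1),\ldots,x_{12}(\rho_s),\,\zeta z
\rangle\!\rangle .
\]
This is a quotient of $\St_6(\Lambda)$, which is perfect
by~\eqref{eq:steinberg}. So $H_1(X'_n)=0$. Also $X'_n$ is not spin, since
$\Pi(X'_n)$ has no subgroup of index two.

By~\eqref{eq:steinberg}, the $\lambda\in\Lambda$ for which all
$x_{ij}(\lambda)$ are trivial in $\Pi(X'_n)$ form a two-sided ideal
containing every $\rho_i$. If $n\in S_0$, this ideal is all of $\Lambda$,
so $\Pi(X'_n)$ is trivial. Then $X'_n$ is simply connected and contains
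an odd sphere. If $n\in S_1$, elementary matrices give a homomorphism
$\Pi(X'_n)\to GL_{6N}(\Z_3)$ sending $z$ to minus the identity. Then
$X'_n$ has a finite spin cover.

Let $Q'_n$ be the double of $X'_n$. It is obtained by reflecting in the
single mirror $\partial X'_n$, and the proof of
Lemma~\ref{lem:reflection} applies to it unchanged. It has the same
fundamental group as $X'_n$, is not spin, and has a handle decomposition
with $2r$ handles of index two. Moreover $\sigma(Q'_n)=0$ and
$\chi(Q'_n)=2(1-g+r)$. Since $H_1(Q'_n)=0$, its intersection form is odd
of rank $2(r-g)$. Put
\[
Z'_n=Q'_n\,\#\,(S^2\x S^2)\,\#\,4rE,\qquad q=r-g+1,\qquad p=q+32r.
\]
Then $Z'_n$ has trivial first homology, trivial Kirby--Siebenmann
invariant, and an odd intersection form with $b_2^+=p$ and $b_2^-=q$.
The remaining claims follow from Lemma~\ref{lem:smoothing} with $k=2r$,
and from Freedman's classification when $n\in S_0$.
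\end{proof}

\begin{rmk}[What the reflections add]\label{rmk:aspherical}
As the last proof shows, doubling the chamber is enough for
undecidability alone. The full reflection trick is what provides
asphericity, and it also gives the following statement: \emph{no
algorithm decides whether a closed aspherical smooth $4$--manifold has a
finite spin cover}.

To see this, take $B$ in Lemma~\ref{lem:chambers} to be Higman's
four-generator group, and take every $b_n$ to be one of its generators.
This group has a finite aspherical presentation~\cite{DyerVasquez}, so
now all the $X_n$ and $Q_n$ are aspherical. For $n\in S_1$, they have
finite spin covers as before. Higman's group has no nontrivial finite
quotients~\cite{Higman}, so $b_n$ dies in every finite quotient of
$\Pi(X_n)$. For $n\in S_0$, the relations~\eqref{eq:frame-group} then
kill $z$ in every finite quotient. By~(F2) and
Lemma~\ref{lem:reflection}, these $Q_n$ have no finite spin cover.
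\end{rmk}

\begin{rmk}[Large covers and unprovable cases]\label{rmk:logic}
Return to the manifolds of Theorem~\ref{thm:main}. For $n\in S_1$, the
least degree of a spin cover of $Q_n$ is not bounded by any computable
function of $n$. Otherwise, checking all covers up to that degree would
separate $S_1$ from $S_0$.

Similarly, if ZFC is consistent, there is an $n$ for which ZFC neither
proves nor refutes that $Z_n$ is smoothable. Indeed, ZFC proves
smoothability for each $n\in S_0$ and refutes it for each $n\in S_1$.
If it settled every case, a search through proofs would separate the two
sets. Any such $n$ lies outside $S_0$, so its manifold $Q_n$ is
aspherical.
\end{rmk}

The fundamental group varies in our examples, and they have no bearing on
the $11/8$ conjecture. They are also orientable, with large signature.
We do not know the answers to the following.

\begin{question}\label{qst:remaining}
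Is there a finitely presented group $\pi$ such that smoothability is
undecidable for closed $4$--manifolds with fundamental group $\pi$?
Is smoothability undecidable for closed nonorientable $4$--manifolds?
\end{question}

One might try to answer the second part by replacing $Q_n$ with the
nonorientable quotient $Y_n$ provided by~\cite[Lemma~3]{Baykur}. This
does not work. Sliding a copy of $E$ around an orientation reversing loop
turns it into $-E$, and $E\#(-E)\approx8(S^2\x S^2)$. Hence
\[
Y_n\,\#\,2kE\approx Y_n\,\#\,8k(S^2\x S^2)
\]
is smoothable for all $n$ and $k$. More generally, every finite
orientable cover of a closed nonorientable $4$--manifold has signature
zero, so the $10/8$ inequality gives no obstruction there.

\end{document}
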